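\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Construction}[Th]{Construction}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Not}[Th]{Notation}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Ass}[Th]{Assumption}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\SH}{\operatorname{SH}}
\newcommand{\RigSH}{\operatorname{RigSH}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\End}{\operatorname{End}}
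\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\id}{\operatorname{id}}

\title{\textsc{Dualisable Vanishing Cycles and a Quadratic Milnor Formula in Every Characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To a function with finite critical locus over a noetherian ring we attach a vanishing cycles spectrum, which lives in a category of rigid analytic motivic spectra with a phase. We prove that it is strongly dualisable, without resolving singularities and without inverting any prime. Its Euler characteristic is the quadratic Milnor number times a universal sign. This holds for every isolated critical point, including wild ones and those in characteristic $2$, and involves neither correction terms nor a Swan conductor. In characteristic $0$ the spectrum refines the stalk of Ayoub's nearby cycles.
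\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Milnor number as an Euler characteristic}

Let $f$ be a function of $n$ variables over a field $k$, with $f(0)=0$ and an isolated critical point at the origin. Its Milnor number is
\[
\mu_f=\dim_k k[[x_1,\dots,x_n]]/(\partial_1f,\dots,\partial_nf).
\]
Over $\mathbb C$, Milnor \cite{Mi} showed that the vanishing cycles have Euler characteristic $\pm\mu_f$. In positive characteristic this fails: by Deligne's formula \cite{De}, $\mu_f$ is the dimension of the space of vanishing cycles plus its Swan conductor.

There is a way to read Deligne's formula in which the extra term disappears. The sum of dimension and Swan conductor is the rank of Laumon's local Fourier transform \cite{La}, and that transform turns additive convolution into tensor product. Convolution is also the product that appears in the Thom--Sebastiani theorem \cite{Il}. So $\mu_f$ is a dimension in every characteristic, provided that dimension is measured with respect to convolution.

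\subsection{Quadratic refinements}

Both sides of Milnor's formula have refinements in the Grothendieck--Witt ring $\GW(k)=\End_{\SH(k)}(\one)$. The quadratic Milnor number $\mu^q_f$ is the class of the Scheja--Storch form on the Jacobian ring, and equals the local $\A^1$-degree of the gradient \cite{KW}. On the other side stands the categorical Euler characteristic of the stalk of Ayoub's nearby cycles spectrum $\Psi_f\one$ \cite{Ay07}.

Levine, Pepin Lehalleur and Srinivas \cite{LPS} compared the two for cones, and Azouri \cite{Az} for a class of semi-quasi-homogeneous singularities. If $k$ has characteristic $0$ and the leading form of $f$ defines a smooth hypersurface of degree $e$, the result is
\begin{equation}\label{Azouri}
\chi_c(\Psi_f\one|_0)-\<1\>=\<e\>-\<1\>+(-\<e\>)^{n-1}\mu^q_f .
\end{equation}

This leaves two difficulties. First, the terms involving $e$ have no evident meaning for a general singularity. The authors of \cite{LPS} note that they have no conceptual interpretation of them, and no quadratic Swan conductor for the wild case. The general relation between the two invariants is also asked for in \cite{EW}.

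Second, an Euler characteristic is defined only for a dualisable object. In positive characteristic, dualisability of $\Psi_f\one$ is a hypothesis in \cite{Az}. The standard dualisability theorems use resolution of singularities, or use alterations and invert the characteristic \cite{EK}. Over an imperfect field there are even smooth curves that are not dualisable integrally \cite[Remark 5.15]{Add}.

We show that both difficulties go away when the Euler characteristic is taken with respect to convolution.

\subsection{Outline and main results}

Let $R$ be a noetherian ring. Section 2 introduces a symmetric monoidal category $\V(R)$. It is generated by objects $[Y,\varphi]$, where $Y$ is a smooth rigid analytic space over $R((t))$ and $\varphi$ is a function on $Y$, the \emph{phase}. Phases add under tensor product. One should think of $[Y,\varphi]$ as an oscillatory integral $\int_Y\psi(\varphi)$, for a character $\psi$ that is trivial on the open unit disc and has integral zero over the closed one.

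The category $\RigSH(R((t)))$ of rigid analytic motivic spectra maps to $\V(R)$ by taking phase zero. This functor has a retraction $\rho$, which is not monoidal. For a field $k$, the resulting map $\GW(k)\to\End_{\V(k)}(\one)$ is injective.

In Section 3 we define the main object.

\begin{Def}\label{introdef}
Let $f\in R[x_1,\dots,x_n]$, and let $C$ be an open and closed subscheme of the critical scheme of $f$ which is finite over $R$. Let $X$ be the tube of $C$ in the analytic affine space over $R((t))$. The \emph{vanishing cycles spectrum} of $f$ along $C$ is
\[
\Phi_f=[X,f/t]\in\V(R).
\]
\end{Def}

For a critical point at the origin over a field, $X$ is the open unit polydisc. The definition commutes with base change and satisfies the Thom--Sebastiani formula. In Section 4 we prove the duality theorem, in which $T$ denotes the Tate sphere.

\begin{Th}[Theorem \ref{duality}]\label{introA}
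The object $\Phi_f$ is strongly dualisable, with dual $\Phi_{-f}\otimes T^{-n}$.
\end{Th}

Section 5 computes the Euler characteristic. Write $\mu^q_f\in\End_{\SH(R)}(\one)$ for the $\A^1$-degree of the gradient along $C$.

\begin{Th}[Quadratic Milnor formula, Theorem \ref{milnor}]\label{introB}
There is an element $\gamma\in\End_{\V(R)}(\one)$, independent of $f$ and $n$, with $\gamma^2=1$ and $\rho(\gamma)=-\<t\>$, such that
\[
\chi(\Phi_f)=\gamma^n\cdot\mu^q_f .
\]
In particular, for every isolated critical point over every field $k$, the Euler characteristic of $\Phi_f$ determines $\mu_f^q\in\GW(k)$, and is equal to it when $n$ is even.
\end{Th}

Section 6 relates $\Phi_f$ to nearby cycles.

\begin{Th}[Theorem \ref{comparison}]\label{introC}
Let $k$ have characteristic $0$, and let $f$ have an isolated critical point at the origin, with $f(0)=0$. Then
\[
\rho(\Phi_f)\simeq\cofib([F]\to\one),
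\]
where $F=\{\|x\|<1,\ f(x)=t\}$ is the analytic Milnor fibre of \cite{NS}. The same holds in any characteristic if $f$ has a tame log resolution.
\end{Th}

By Ayoub, Ivorra and Sebag \cite{AIS}, in characteristic $0$ the motive of $F$ computes $\Psi_f\one|_0$. Thus \eqref{Azouri} concerns $\chi(\rho\Phi_f)$, while Theorem \ref{introB} concerns $\chi(\Phi_f)$. The correction terms measure the failure of $\rho$ to preserve traces. Section 7 illustrates this, and wild ramification, in one variable.

\begin{Rem}
We do not prove that $\Psi_f\one$ itself is dualisable in $\SH(k)$ in positive characteristic. That does not follow from Theorem \ref{introA}, because $\rho$ is not monoidal. We also do not treat critical loci of positive dimension over $R$.
\end{Rem}

\begin{Rem}
Several ingredients come from elsewhere. The category $\V(R)$ is a local version of exponential motives \cite{KS,GP}, and its defining relations are those of additive characters in motivic integration \cite{HK,CL}. The duality maps follow the pattern of Dold and Puppe \cite{DP}. The divided differences used in Section 5 are those of the stabilised diagonal for matrix factorisations \cite{Dy,PV}. Deducing a conductor formula from duality for a convolution product is the strategy of To\"en and Vezzosi \cite{TV}. Takeuchi \cite{Ta} related the discriminant of $\mu^q_f$ to local epsilon factors. For the motivic Thom--Sebastiani theorem see \cite{TS}.
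\end{Rem}

\section{Motivic spectra with a phase}

\subsection{The category}

\begin{Not}
Let $R$ be a noetherian ring and $S$ the rigid generic fibre of $\Spf R[[t]]$. Rigid spaces over $S$ are regarded as adic spaces.

The maximal generisation of a point has a real-valued absolute value, which we normalise by $|t|=1/2$. Throughout, $|h(y)|$ refers to this absolute value, and $\|\cdot\|$ is the maximum of the absolute values of a tuple. With this convention the conditions $|h|<c$ and $|h|>c$ define open subsets, and $|h|\le c$ defines a closed subset.

We write $\A^n$ and $\Gm$ for the analytic affine space and multiplicative group. We write $\B^1\subset\A^1$ for the affinoid unit disc, with coordinate $s$, and $\D=\{|s|<1\}$ for the open unit disc. Both are open subgroups of $\A^1$.

We write $\RigSH(R((t)))$, or $\RigSH(S)$, for the category of rigid analytic motivic spectra in the Nisnevich topology \cite{Ay15,AGV}, and $[Y]$ for the suspension spectrum of $Y$. Analytification is a symmetric monoidal functor $\SH(R((t)))\to\RigSH(S)$ \cite[\S2.2]{AGV}. We use it to regard endomorphisms of the algebraic sphere, such as $\<t\>$, as endomorphisms of the analytic one. The Tate sphere is $T=\cofib([\Gm]\to[\A^1])$.
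\end{Not}

\begin{Def}\label{defV}
Let $\mathcal P$ be the category of pairs $(Y,\varphi)$, with $Y$ smooth over $S$ and $\varphi\in\mathcal O(Y)$. A morphism $(Y,\varphi)\to(Y',\varphi')$ is a map $g:Y\to Y'$ such that $|g^*\varphi'-\varphi|<1$ everywhere on $Y$. The category is symmetric monoidal under
\[
(Y,\varphi)\otimes(Y',\varphi')=(Y\times Y',\varphi+\varphi').
\]
Start from presheaves of spectra on $\mathcal P$, with Day convolution. Impose \v Cech descent for Nisnevich covers of $Y$ and invariance under $Y\times\B^1\to Y$, with phases pulled back from $Y$. Then invert $T$, with phase zero. Call the result $\mathbf E(R)$.

The category $\V(R)$ is the quotient of $\mathbf E(R)$ by the localising tensor ideal generated by $(\B^1,s)$. We write $[Y,\varphi]$ for the image of $(Y,\varphi)$.
\end{Def}

All the relations are stable under tensor product with objects of $\mathcal P$. Hence $\V(R)$ is a presentably symmetric monoidal stable $\infty$-category; see \cite{Ro} for the inversion of $T$. There is a symmetric monoidal functor
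\[
\iota:\RigSH(S)\to\V(R),\qquad [Y]\mapsto[Y,0],
\]
which we often omit from the notation. A ring map $R\to R'$ induces a symmetric monoidal functor $\V(R)\to\V(R')$.

\begin{Lemma}\label{flow}
Suppose there is a map $a:Y\times\B^1\to Y$ with $a(y,0)=y$ and
\[
|\varphi(a(y,s))-\varphi(y)-s|<1 .
\]
Then $[Y,\varphi]=0$.
\end{Lemma}

\begin{proof}
The zero section and $a$ make $(Y,\varphi)$ a retract of $(Y,\varphi)\otimes(\B^1,s)$ in $\mathcal P$.
\end{proof}

\subsection{Supports}

For a closed subset $Z\subset Y$ put
\[
[Y,\varphi]_Z=\cofib\bigl([Y\setminus Z,\varphi]\to[Y,\varphi]\bigr).
\]
The following rules are immediate from the definition and from descent for open covers.
\begin{enumerate}
\item A morphism $g$ of $\mathcal P$ with $g^{-1}(Z')\subset Z$ induces $[Y,\varphi]_Z\to[Y',\varphi']_{Z'}$. In particular, supports can be made smaller.
\item A morphism $h:(Y\times\B^1,\varphi)\to(Y',\varphi')$ with $h^{-1}(Z')\subset Z\times\B^1$ gives a homotopy between the maps induced at $s=0$ and $s=1$.
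\item (Excision.) The object $[Y,\varphi]_Z$ does not change if $Y$ is replaced by an open neighbourhood of $Z$.
\item $[Y,\varphi]_Z\otimes[Y',\varphi']_{Z'}\simeq[Y\times Y',\varphi+\varphi']_{Z\times Z'}$.
\end{enumerate}
Thus $T^n=[\A^n]_{\{0\}}$. For $c>0$ let $Q_c=\{\|x\|\le c\}$, a closed subset of $\A^n$.

\begin{Lemma}\label{sphere}
The map $[\A^n]_{Q_c}\to[\A^n]_{\{0\}}=T^n$ is an equivalence.
\end{Lemma}

\begin{proof}
By rule 4 we may take $n=1$. We must show that $\{|x|>c\}\subset\Gm$ is an equivalence. After inverting $x$, this is the inclusion $D'\setminus\{0\}\subset\A^1\setminus\{0\}$, where $D'=\{|x|<1/c\}$. Both $D'$ and $\A^1$ are contracted by $x\mapsto sx$, and $[D']_{\{0\}}\simeq[\A^1]_{\{0\}}$ by excision. The claim follows from the two cofibre sequences.
\end{proof}

\subsection{The retraction}

We now check that the relation $[\B^1,s]=0$ loses none of the information we are interested in.

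\begin{Prop}\label{rho}
There is a colimit-preserving, $\RigSH(S)$-linear functor $\rho:\V(R)\to\RigSH(S)$ with
\[
\rho[Y,\varphi]=\cofib\bigl([\varphi^{-1}(1+\D)]\to[\varphi^{-1}(\B^1)]\bigr).
\]
It satisfies $\rho\circ\iota\simeq\id$.
\end{Prop}

\begin{proof}
Let $\Theta$ be $1+\D$ or $\B^1$. It is open in $\A^1$ and stable under translation by $\D$. So $(Y,\varphi)\mapsto\varphi^{-1}(\Theta)$ is a functor from $\mathcal P$ to smooth rigid spaces. It preserves Nisnevich covers and their \v Cech nerves, and commutes with products by spaces of phase zero. It therefore extends to a colimit-preserving $\RigSH(S)$-linear functor on $\mathbf E(R)$. Define $\rho$ on $\mathbf E(R)$ as the cofibre of the natural map between the two functors.

To descend to $\V(R)$, we need $\rho(Y\times\B^1,\varphi+s)=0$ for all $(Y,\varphi)$. Put $Y_0=\varphi^{-1}(\B^1)$. The preimage of $\B^1$ under $\varphi+s$ is $Y_0\times\B^1$. The preimage of $1+\D$ is isomorphic over $Y_0$ to $Y_0\times\D$, by means of $\varphi+s-1$. Both project to $Y_0$ by equivalences, so the cofibre vanishes.

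If $\varphi=0$, the two preimages are $\emptyset$ and $Y$. This gives the last assertion.
\end{proof}

For a field $k$ we identify $\End_{\SH(k)}(\one)$ with the Grothendieck--Witt ring $\GW(k)$ of symmetric bilinear forms; see \cite{Mo} and \cite[Theorem 10.12]{BH}.

\begin{Prop}\label{injective}
For every field $k$, the map $\GW(k)\to\End_{\V(k)}(\one)$ is injective.
\end{Prop}

\begin{proof}
By Proposition \ref{rho} it suffices to prove this for $\RigSH(k((t)))$. In characteristic $0$ it follows from \cite[Scholie 1.3.26]{Ay15}. The following argument works in general.

Let $E\in\SH(k)$. For a $k[[t]]$-algebra $A$ topologically of finite type, put
\[
\nu_A(E)=i^*j_*E_{A[1/t]}\in\SH(A/t),
\]
where $i$ and $j$ are the inclusions of $\Spec A/t$ and $\Spec A[1/t]$ in $\Spec A$.

The functor $j_*$ commutes with pullback along regular morphisms. This follows from Popescu's theorem together with smooth base change and continuity \cite[Appendix C]{Ho}. The ring $A$ is excellent \cite{Va}, so the map from a finitely generated $A$-algebra to its $t$-adic completion is regular. This has two consequences.
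\begin{itemize}
\item The objects $\nu_A(E)$ commute with smooth pullback of formal schemes. In particular they glue to an object on the special fibre of any formal scheme of finite type over $k[[t]]$.
\item By proper base change, these objects are preserved by pushforward along admissible blow-ups.
\end{itemize}
Their global sections form a presheaf of spectra on formal schemes, which satisfies Nisnevich descent and inverts admissible blow-ups. It therefore defines a Nisnevich sheaf $N_E$ on rigid spaces \cite[\S\S1.2, 1.4]{AGV}. By the first point $N_E$ is $\B^1$-invariant, and
\[
N_E(Y^{an}_{k((t))})=\operatorname{Map}_{\SH(k)}\bigl(\Sigma^\infty Y_+,\nu_{k[[t]]}(E)\bigr),
\]
naturally in the smooth projective $k$-scheme $Y$. The map $k[t]\to k[[t]]$ is regular, so $\nu_{k[[t]]}(E)$ can be computed on the affine line. It is $E\oplus\Sigma^{-1,-1}E$.

Now let $\xi=\sum_a m_a\<a\>$ vanish in $\RigSH(k((t)))$. Each $\<a\>$ is represented by a pointed automorphism of $\PP^1$. Since $\PP^1$ is compact, $\xi$ acts as zero on $(\PP^1)^{\wedge m}$ for some $m$, already in the category of $\B^1$-invariant Nisnevich sheaves of spectra. Evaluate $N_E$ on this object, with $E=(\PP^1)^{\wedge m}$. We find that $\xi$ acts as zero on $\pi_0\operatorname{Map}(\one,\one\oplus\Sigma^{-1,-1}\one)$. This module contains $\GW(k)$, so $\xi=0$.
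\end{proof}

\section{The vanishing cycles spectrum}

\subsection{Definition and formal properties}

The following data are fixed in Sections 3, 4 and 5.

\begin{Ass}\label{assumption}
We have $f\in R[x_1,\dots,x_n]$, and $C$ is an open and closed subscheme of
\[
\Spec R[x]/(\partial_1f,\dots,\partial_nf)
\]
which is finite over $R$.
\end{Ass}

Let $I\subset R[x]$ be the ideal of $C$. Choose generators $g=(g_1,\dots,g_m)$ of $I$ that include a monic polynomial in each variable $x_j$. Then $\|g(x)\|\le1$ implies $\|x\|\le1$. Put $r=|t|^{1/2}$ and
\[
X=\{x\in\A^n:\|g(x)\|<1\},\qquad Z=\{x\in\A^n:\|g(x)\|\le r\},\qquad\varphi=f/t .
\]
The open set $X$ is the \emph{tube} of $C$. The set $Z$ is closed in $\A^n$, and $Z\subset X\subset Q_1$. Neither depends on the generators. As in Definition \ref{introdef}, we put $\Phi_f=[X,\varphi]$.

We shall use two estimates. First, for $h\in R[x]$ and $x,y\in Q_1$,
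\begin{equation}\label{lipschitz}
|h(x)-h(y)|\le\|x-y\| .
\end{equation}
In particular, $X$ is stable under translations of norm less than $1$.

Second, let $J\subset I$ be the Jacobian ideal. Since $C$ is open and closed in the critical scheme, there is an $h$ with $1-h\in I$ and $hI\subset J$. On $X$ we have $|h|=1$, and therefore
\begin{equation}\label{gradient}
\|g(x)\|=\|\nabla f(x)\|\qquad(x\in X).
\end{equation}

\begin{Prop}\label{formal}
\begin{enumerate}
\item The formation of $\Phi_f$ commutes with every base change $R\to R'$ of noetherian rings.
\item If $C$ is a disjoint union, then $\Phi_f$ is the corresponding direct sum.
\item For $f(x)+f'(x')$ and the subscheme $C\times C'$, we have $\Phi_{f+f'}\simeq\Phi_f\otimes\Phi_{f'}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Tubes commute with base change, disjoint unions and products.
\end{proof}

\begin{Rem}\label{germs}
Let $R=k$ be a field and let $C$ be supported at the origin. Then $X=\D^n$. Every element of $k[[x]]$ converges on $\D^n$, and formal changes of coordinates act on $\D^n$. So $\Phi_f$ depends only on the formal germ of $f$.

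A germ with finite Milnor number is finitely determined \cite{BGM}, hence is a polynomial in suitable coordinates. Assumption \ref{assumption} therefore covers every isolated critical point on a smooth variety, once scalars are extended to its residue field.
\end{Rem}

\subsection{Stationary phase}

The next statement does the work usually done by a resolution of singularities: it says that the outer part of the tube contributes nothing.

\begin{Prop}\label{stationary}
We have $[X\setminus Z,\pm\varphi]=0$. Equivalently, the maps $\Phi_{\pm f}\to[X,\pm\varphi]_Z$ are equivalences.
\end{Prop}

\begin{proof}
It suffices to treat $\varphi$. By \eqref{gradient}, $X\setminus Z$ is covered by the open sets
\[
V_i=\{x\in X:|\partial_if(x)|>r\}.
\]
By descent it is enough to show that $[V,\varphi]=0$ when $V$ is the intersection of some of the $V_j$. Choose $i$ with $V\subset V_i$, let $e_i$ be the $i$-th basis vector, and put
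\[
a(x,s)=x+\delta e_i,\qquad\delta=\frac{ts}{\partial_if(x)} .
\]
Then $|\delta|<r$. By \eqref{lipschitz}, the point $a(x,s)$ lies in $X$, and it lies in $V_j$ whenever $x$ does. So $a$ maps $V\times\B^1$ to $V$.

Taylor expansion gives
\[
f(a(x,s))=f(x)+ts+\delta^2h(x,\delta)
\]
for a polynomial $h$ over $R$. Since $|\delta|^2<|t|$, Lemma \ref{flow} applies.
\end{proof}

\section{Duality}

We write $\tau$ for the symmetry of a symmetric monoidal category, and use the following standard criterion.

\begin{Lemma}\label{criterion}
Let $L$ be an invertible object, and let $\eta:L\to A\otimes B$ and $\varepsilon:B\otimes A\to L$ be morphisms. Suppose that
\[
(\id_A\otimes\varepsilon)(\eta\otimes\id_A)=\tau:L\otimes A\to A\otimes L,
\]
and that $(\varepsilon\otimes\id_B)(\id_B\otimes\eta)$ is invertible. Then $A$ is strongly dualisable with dual $B\otimes L^{-1}$, and
\[
\varepsilon\circ\tau\circ\eta=\chi(A)\cdot\id_L .
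\]
\end{Lemma}

\begin{proof}
After tensoring with $L^{-1}$, the two morphisms give a copairing and a pairing between $A$ and $B\otimes L^{-1}$ for which both zigzag composites are invertible. Hence the copairing is the coevaluation of a duality. Identify $B$ with $A^\vee\otimes L$ accordingly. The first hypothesis then forces $\varepsilon$ to be the evaluation, tensored with $L$. The last formula is now the definition of $\chi(A)$, tensored with $L$.
\end{proof}

\begin{Construction}[The copairing]\label{copairing}
The diagonal is a morphism
\[
(X,0)\to(X\times X,\varphi(x)-\varphi(y))
\]
in $\mathcal P$. Using Lemma \ref{sphere}, excision and Proposition \ref{stationary}, we define
\[
\eta:\ T^n\simeq[\A^n]_{Q_1}\to[\A^n]_Z\simeq[X]_Z\to[X\times X,\varphi(x)-\varphi(y)]_{Z\times Z}\simeq\Phi_f\otimes\Phi_{-f}.
\]
The support $Z\times Z$ may be replaced by $Z\times X$ or by $X\times Z$. All three have preimage $Z$ under the diagonal, and by Proposition \ref{stationary} they give the same morphism $\eta$.
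\end{Construction}

\begin{Construction}[The pairing]
Let $\Delta\subset X\times X$ be the diagonal, and put
\[
N=\{(y,z)\in\A^n\times X:\|y-z\|<|t|\}.
\]
This is an open neighbourhood of $\Delta$ in $X\times X$. By \eqref{lipschitz} we have $|\varphi(z)-\varphi(y)|<1$ on $N$. So $(y,z)\mapsto y-z$ is a morphism $(N,\varphi(z)-\varphi(y))\to(\A^n,0)$. We define
\[
\varepsilon:\ \Phi_{-f}\otimes\Phi_f\to[X\times X,\varphi(z)-\varphi(y)]_\Delta\simeq[N,\varphi(z)-\varphi(y)]_\Delta\xrightarrow{\,y-z\,}[\A^n]_{\{0\}}=T^n .
\]
\end{Construction}

\begin{Th}\label{duality}
The morphisms $\eta$ and $\varepsilon$ satisfy the hypotheses of Lemma \ref{criterion}. In particular, $\Phi_f$ is strongly dualisable with dual $\Phi_{-f}\otimes T^{-n}$.
\end{Th}

\begin{proof}
Consider the composite
\[
T^n\otimes\Phi_f\to\Phi_f\otimes\Phi_{-f}\otimes\Phi_f\to\Phi_f\otimes T^n.
\]
Use the support $Z\times X$ for $\eta$, and identify the target with $[X,\varphi]_Z\otimes T^n$. The first arrow is induced by $(x,z)\mapsto(x,x,z)$, and the second by $(x,y,z)\mapsto(x,y-z)$. Let $\Delta_Z\subset\Delta$ be the part of the diagonal lying over $Z$. By naturality of excision, the composite is
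\[
[\A^n\times X,\varphi(z)]_{Q_1\times X}\to[\A^n\times X,\varphi(z)]_{\Delta_Z}\simeq[N,\varphi(z)]_{\Delta_Z}\xrightarrow{\,u\,}[X\times\A^n,\varphi]_{Z\times\{0\}},
\]
where $u(x,z)=(x,x-z)$. We deform it in two steps.

\textbf{Step 1.} Consider
\[
N\times\B^1\to X\times\A^n,\qquad(x,z,s)\mapsto\bigl(z+s(x-z),\,x-z\bigr).
\]
Since $\|x-z\|<|t|$, the first entry lies in $X$, and its phase differs from $\varphi(z)$ by less than $1$. The preimage of $Z\times\{0\}$ is $\Delta_Z\times\B^1$. So we may replace $u$ by $(x,z)\mapsto(z,x-z)$.

This last map is a morphism of $\mathcal P$ on the whole of $(\A^n\times X,\varphi(z))$. The excision step is therefore no longer needed, and the composite is simply the map it induces.

\textbf{Step 2.} Consider
\[
\A^n\times X\times\B^1\to X\times\A^n,\qquad(x,z,s)\mapsto(z,\,x-sz).
\]
It preserves the phase. Since $\|z\|\le1$, the preimage of $Z\times\{0\}$ lies in $Q_1\times X\times\B^1$. So the composite is induced by $(x,z)\mapsto(z,x)$. Under our identifications, this is $\tau$.

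For the other composite, $\Phi_{-f}\otimes T^n\to T^n\otimes\Phi_{-f}$, use the support $X\times Z$ for $\eta$. The composite is then induced by $(y,x)\mapsto(y-x,x)$ near the diagonal. The same two homotopies deform this first to $(y-x,y)$ and then to $(-x,y)$, which induces an equivalence.
\end{proof}

\section{The quadratic Milnor formula}

\subsection{The hyperbolic form}

Let $q=\sum_ia_ib_i$ on $\A^n\times\A^n$, and put $H_n=[\A^{2n},q/t]$. Thus $H_n=H_1^{\otimes n}$.

\begin{Lemma}\label{hyperbolic}
The map $H_n\to[\A^{2n},q/t]_W$ is an equivalence for each of the supports
\[
W=Q_r\times Q_r,\qquad\A^n\times Q_r,\qquad\A^n\times\{0\},\qquad\{0\}\times\A^n .
\]
\end{Lemma}

\begin{proof}
Where $b_i\neq0$, the substitution $a_i\mapsto a_i+ts/b_i$ adds $s$ to $q/t$. It does not change $b$, and where $|b_i|>r$ it moves $a$ by less than $r$. The same holds with $a$ and $b$ exchanged.

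In the first two cases, cover the complement of $W$ by sets of the form $\{|a_i|>r\}$ and $\{|b_i|>r\}$. In the last two, cover it by the sets $\{b_i\ne0\}$ or by the sets $\{a_i\ne0\}$. Every intersection of members of such a cover is preserved by one of the substitutions, so Lemma \ref{flow} applies to it.
\end{proof}

The open set $\{|q|<|t|\}$ contains $\A^n\times\{0\}$, and the phase is equivalent to zero on it. Lemma \ref{hyperbolic} and excision therefore give an equivalence
\[
\beta:H_n\simeq[\A^{2n},q/t]_{\A^n\times\{0\}}\simeq[\A^{2n},0]_{\A^n\times\{0\}}\xrightarrow{\ b\ }T^n .
\]
In the same way, the support $\{0\}\times\A^n$ and the map $-a$ give an equivalence $\alpha:H_n\to T^n$.

\begin{Def}
For $n=1$, let $\gamma=\alpha\beta^{-1}\in\End_{\V(R)}(T)=\End_{\V(R)}(\one)$.
\end{Def}

For general $n$, both $\alpha$ and $\beta$ are $n$-th tensor powers of the maps for $n=1$. Hence $\alpha\beta^{-1}=\gamma^n$.

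\begin{Prop}\label{gamma}
We have $\gamma^2=1$ and $\rho(\gamma)=-\<t\>$.
\end{Prop}

\begin{proof}
The involution $\sigma(a,b)=(-b,-a)$ preserves $q$, and $\alpha=\beta\sigma$. So $\gamma$ is the scalar by which $\sigma$ acts on $H_1\simeq T$, and $\gamma^2=1$.

We compute the action of $\sigma$ on $\rho(H_1)$. The space $\{ab/t\in\B^1\}$ is contracted by $(a,b)\mapsto(sa,sb)$. The space $\{ab/t\in1+\D\}$ is isomorphic to $\Gm\times\D$, and is equivalent to its $\sigma$-stable subspace $\{ab=t\}\cong\Gm$. Thus
\[
\rho(H_1)\simeq\cofib([\Gm]\to\one),
\]
with $\sigma$ acting through $b\mapsto-t/b$. On this cofibre, multiplication by a unit $c$ acts as $\<c\>$, and inversion acts as $-\<-1\>$ \cite{Mo}. Hence $\rho(\gamma)=-\<-1\>\<-t\>=-\<t\>$.
\end{proof}

The map $b\mapsto(0,b)$ is a morphism $(\A^n,0)\to(\A^{2n},q/t)$. It defines
\[
\lambda:T^n\simeq[\A^n]_{Q_r}\to[\A^{2n},q/t]_{Q_r\times Q_r}\simeq H_n .
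\]

\begin{Lemma}\label{lagrangian}
We have $\alpha\lambda=\gamma^n$.
\end{Lemma}

\begin{proof}
By Lemma \ref{hyperbolic}, $\lambda$ can also be computed with the support $\A^n\times Q_r$. This contains the support $\A^n\times\{0\}$ that defines $\beta$. So $\beta\lambda$ is induced by the identity of $\A^n$, that is, $\lambda=\beta^{-1}$.
\end{proof}

\subsection{The degree of the gradient}

Let $U$ be a Zariski neighbourhood of $C$ in algebraic affine space which meets the critical scheme only in $C$.

\begin{Def}
The \emph{quadratic Milnor number} $\mu^q_f\in\End_{\SH(R)}(\one)$ is the composite
\[
T^n\simeq\PP^n/\PP^{n-1}\to\PP^n/(\PP^n\setminus C)\simeq U/(U\setminus C)\xrightarrow{\ \nabla f\ }T^n ,
\]
where the first equivalence is inverse to $\PP^n/\PP^{n-1}\to\PP^n/(\PP^n\setminus\{0\})\simeq T^n$.
\end{Def}

For a critical point at the origin over a field, this is the local $\A^1$-degree of $\nabla f$. By the main theorem of \cite{KW}, it is the class of the Scheja--Storch (or Eisenbud--Khimshiashvili--Levine) form on the Jacobian ring. It is therefore the invariant used in \cite{LPS,Az}.

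\begin{Lemma}\label{degree}
The image of $\mu^q_f$ in $\RigSH(S)$ is the composite
\[
T^n\simeq[\A^n]_{Q_1}\to[X]_Z\xrightarrow{\ \nabla f\ }[\A^n]_{Q_r}\simeq T^n .
\]
\end{Lemma}

\begin{proof}
The middle map is defined because $Z=X\cap(\nabla f)^{-1}(Q_r)$, by \eqref{gradient}.

The set $Q_1$ is closed in the analytic $\PP^n$ and misses $\PP^{n-1}$. It contains both the origin and $C^{an}$. So the two collapse maps out of $\PP^n/\PP^{n-1}$ factor, after analytification, through $[\A^n]_{Q_1}$. By excision, the image of $\mu^q_f$ is therefore
\[
T^n\simeq[\A^n]_{Q_1}\to[X]_{C^{an}}\xrightarrow{\ \nabla f\ }[\A^n]_{\{0\}}.
\]
This is the stated composite, with the supports $Z$ and $Q_r$ made smaller.
\end{proof}

\subsection{The trace}

\begin{Th}\label{milnor}
Under Assumption \ref{assumption}, we have $\chi(\Phi_f)=\gamma^n\cdot\mu^q_f$ in $\End_{\V(R)}(\one)$.
\end{Th}

\begin{proof}
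By Theorem \ref{duality} and Lemma \ref{criterion}, we have to compute $\varepsilon\tau\eta$.

Choose polynomials $b_i\in R[x,y]$ with
\[
f(x)-f(y)=\sum_i(x_i-y_i)\,b_i(x,y).
\]
Then $b(x,x)=\nabla f(x)$, and
\[
G:(X\times X,\varphi(x)-\varphi(y))\to(\A^{2n},q/t),\qquad G(x,y)=(x-y,\,b(x,y)),
\]
is a morphism of $\mathcal P$. It induces $G_*:\Phi_f\otimes\Phi_{-f}\to H_n$.

The preimage of $\{0\}\times\A^n$ under $G$ is $\Delta$. Near $\Delta$, the morphism $\varepsilon\tau$ is induced by $y-x$, which is $-a\circ G$. Hence
\begin{equation}\label{first}
\varepsilon\tau=\alpha G_* .
\end{equation}

Next, suppose $\|x-y\|\le r$ and $\|b(x,y)\|\le r$. Then $\|\nabla f(x)\|\le r$ by \eqref{lipschitz}, so $x\in Z$. Thus $G^{-1}(Q_r\times Q_r)\subset Z\times X$. By Proposition \ref{stationary} and Lemma \ref{hyperbolic}, we may therefore compute $G_*$ as
\[
[X\times X,\varphi(x)-\varphi(y)]_{Z\times X}\to[\A^{2n},q/t]_{Q_r\times Q_r}.
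\]
On the diagonal, $G(x,x)=(0,\nabla f(x))$. Construction \ref{copairing} and Lemma \ref{degree} now give
\begin{equation}\label{second}
G_*\eta=\lambda\circ\mu^q_f .
\end{equation}
Combining \eqref{first}, \eqref{second} and Lemma \ref{lagrangian}, we obtain $\varepsilon\tau\eta=\alpha\lambda\mu^q_f=\gamma^n\mu_f^q$.
\end{proof}

\begin{Cor}\label{field}
Let $k$ be any field, and let $f\in k[[x_1,\dots,x_n]]$ have an isolated critical point. Then $\Phi_f=[\D^n,f/t]$ is strongly dualisable, and
\[
\rho\bigl(\chi(\Phi_f)\bigr)=(-\<t\>)^n\,\mu^q_f .
\]
Moreover, $\mu^q_f$ is the only element of $\GW(k)$ whose image in $\V(k)$ is $\gamma^n\chi(\Phi_f)$.
\end{Cor}

\begin{proof}
By Remark \ref{germs} we may take $f$ to be a polynomial. Apply Theorems \ref{duality} and \ref{milnor}, together with Propositions \ref{rho}, \ref{injective} and \ref{gamma}.
\end{proof}

\section{Comparison with nearby cycles}

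In this section $R=k$ is a field, $C$ is supported at the origin, and $f(0)=0$. Thus $X=\D^n$. Consider the subspaces
\[
F=\varphi^{-1}(1)\ \subset\ F^+=\varphi^{-1}(1+\D)\ \subset\ M=\varphi^{-1}(\B^1)\ \subset\ X .
\]
Here $F$ is the analytic Milnor fibre. By definition, $\rho(\Phi_f)$ is the cofibre of $[F^+]\to[M]$, the motive of a Milnor tube relative to a thickened Milnor fibre.

\begin{Def}
A \emph{log resolution} of $f$ is a proper morphism $\pi:U'\to U$ to a Zariski neighbourhood of the origin such that:
\begin{itemize}
\item $U'$ is smooth, and $\pi$ is an isomorphism away from the origin;
\item the support $E$ of $\pi^{-1}(0)$ is a divisor;
\item the divisor of $f\circ\pi$ is supported on a simple normal crossing divisor over $k$.
\end{itemize}
It is \emph{tame} if the multiplicities of $f\circ\pi$ along the components of $E$ are invertible in $k$.
\end{Def}

In characteristic $0$ a tame log resolution exists, by Hironaka's theorem.

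\begin{Th}\label{comparison}
If $f$ has a log resolution, then $[M]\simeq\one$. If it has a tame one, then also $[F]\simeq[F^+]$, so that
\[
\rho(\Phi_f)\simeq\cofib([F]\to\one).
\]
\end{Th}

\begin{proof}
Let $X'$ and $M'$ be the preimages of $X$ and $M$ under $\pi$. For an open $W\subset U'$, let $W^{rig}$ be the generic fibre of the $t$-adic completion of $W\times_k k[[t]]$.

Cover $U'$ by finitely many affine opens $W$ with \'etale coordinates $y$ such that
\[
f\circ\pi=u\prod_jy_j^{N_j}
\]
with $u$ a unit, and such that each component of $E$ meeting $W$ is cut out by one coordinate. Since $\pi$ is proper, $X'$ is covered by the open sets $\{|y_i|<1\}\subset W^{rig}$, where $y_i$ cuts out a component of $E$. A non-empty intersection of such sets has the form
\[
V=\{|y_i|<1\text{ for all }i\in L\}\subset W'^{\,rig},
\]
with $W'$ open in a chart and $L$ a non-empty set of indices. Since $y$ is \'etale, a change of the coordinates of a point by a vector of norm less than $1$ lifts uniquely to a nearby point of $W'^{\,rig}$, and does so analytically.

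\textbf{The Milnor tube.} Multiply the coordinates $y_i$ with $i\in L$ by $s\in\B^1$. This deforms $V$ onto its subspace $\{y_i=0\text{ for }i\in L\}$, which lies in $M'$. The deformation multiplies $f$ by a power-bounded function, so it preserves $V\cap M'$. Hence $[V\cap M']\simeq[V]$, and by descent $[M']\simeq[X']$.

The open set $M$ contains the origin, and $\pi$ is an isomorphism elsewhere. By excision, the maps $[M]\to[X]$ and $[M']\to[X']$ have the same cofibre. Thus $[M]\simeq[X]\simeq\one$.

\textbf{The Milnor fibre.} Suppose $\pi$ is tame. Fix $i\in L$, and for $x\in V$ and $c\in\D$ let $x_c\in V$ be obtained by multiplying $y_i$ by $1+c$. Then $f(x_c)=(1+\theta_x(c))f(x)$, where
\[
\theta_x(c)=(1+c)^{N_i}\,\frac{u(x_c)}{u(x)}-1 .
\]
This is a power series in $c$ with power-bounded coefficients and no constant term. Its linear coefficient is $N_i+y_i\,\partial_iu/u$, a unit because $|y_i|<1$. So $\theta_x$ is an automorphism of $\D$, depending analytically on $x$.

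It follows that $(x,c)\mapsto x_c$ is an isomorphism $(V\cap F)\times\D\to V\cap F^+$, where we identify $F$ and $F^+$ with their preimages in $X'$. Hence $[V\cap F]\simeq[V\cap F^+]$, and by descent $[F]\simeq[F^+]$.
\end{proof}

\begin{Rem}
In characteristic $0$, Ayoub \cite{Ay15} identifies $\RigSH(k((t)))$ with the quasi-unipotent part of $\SH(\mathbb G_{m,k})$. By the main theorem of \cite{AIS}, the fibre at $1$ of the cohomological motive of $F$ is $\Psi_f\one|_0$. By Theorem \ref{comparison}, the vanishing part of this stalk is therefore obtained from $\Phi_f$ by applying $\rho$, dualising, and taking the fibre at $1$.
\end{Rem}

\section{The case of functions of one variable}

The three phenomena mentioned in the introduction are already visible for $n=1$.

\begin{Ex}[The correction term]
Let $f=x^2$, over a field of characteristic different from $2$. Then $\mu^q_f=\<2\>$, and $F$ is the spectrum of $k((\sqrt t))$. The Euler characteristic of $F$ is the trace form $\<2\>+\<2t\>$ \cite{Ho}. Theorem \ref{comparison} and Corollary \ref{field} give
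\[
\chi(\rho\Phi_f)=\<1\>-\<2\>-\<2t\>,\qquad\rho(\chi(\Phi_f))=-\<2t\> .
\]
The two differ by $\<2\>-\<1\>$. This is the term $\<e\>-\<1\>$ of \eqref{Azouri}.
\end{Ex}

\begin{Ex}[Wild ramification]
Let $k$ have characteristic $p$, possibly $p=2$, and let $f=x^p+x^{p+m}$ with $m\geq 1$ prime to $p$. The Milnor fibre has $p$ geometric points for every $m$, whereas $f'=mx^{p+m-1}$. So $\mu^q_f$ has rank $(p-1)+m$, and the excess $m$ is the Swan conductor in Deligne's formula. By Corollary \ref{field}, $\chi(\Phi_f)$ determines the whole of $\mu^q_f$, including this excess.
\end{Ex}

\begin{Ex}[Change of characteristic]
Let $R=\mathbb Z_p$ and $f=x^p+x^{p+1}$. Since $f'=x^{p-1}(p+(p+1)x)$, the critical scheme is finite over $R$. By Theorem \ref{duality}, $\Phi_f$ is dualisable over $\mathbb Z_p$, without inverting $p$.

By Proposition \ref{formal}, its base change to $\mathbb F_p$ is the vanishing cycles spectrum of a single wild critical point. Its base change to $\mathbb Q_p$ is the direct sum of the spectra of two tame critical points, with Milnor numbers $p-1$ and $1$.
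\end{Ex}

\end{document}
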